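# Weighted geometric set cover in time $n^{\mathrm{poly}(\log\log n)}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mustafa, Raman and Ray gave a $(1+\varepsilon)$-approximation for weighted set cover by planar pseudodisks, and by halfspaces in $\mathbb R^3$, in time $n^{(\varepsilon^{-1}\log n)^{O(1)}}$. We reduce the time to $n^{(\varepsilon^{-1}\log\log n)^{O(1)}}$. Our algorithm is deterministic and uses only the incidence matrix and the weights. It applies to every set system with hereditary minor-free supports, and so also to weighted hitting set and weighted dominating set for pseudodisks.

## 1. Introduction

An instance of weighted set cover consists of a finite set $P$ of *points* and an indexed family $V$ of subsets of $P$, called *items*, with positive weights $w_v$. We want a subfamily covering $P$ of minimum weight $\mathrm{OPT}$. We assume that $V$ covers $P$, and put $n=|P|+|V|$.

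### Previous results

Mustafa, Raman and Ray [MRR], building on Adamaszek and Wiese [AW], gave approximation schemes with running time $n^{(\varepsilon^{-1}\log n)^{O(1)}}$ for pseudodisks and for halfspaces in $\mathbb R^3$. To my knowledge, an exponent polynomial in $\log n$ remains the best known, even for disks of arbitrary radii.

Polynomial-time schemes are known for unweighted instances [MR, RR] and for special weighted cases such as unit disks [LJ]. In general, the best known polynomial-time ratio is a constant, obtained by quasi-uniform sampling [V, CGKS]. That method also gives constant ratios for weighted domination of pseudodisks [ADEP], for regions of bounded piercing degree [BRR], and for balls in planar graphs [BC]. Covering by equal-radius balls in planar graphs also has a quasi-polynomial scheme [PLW].

### New results

Fix $t\ge5$. Call an instance **$t$-supported** if for every $U\subseteq V$ there is a $K_t$-minor-free graph $G_U$ on $U$ in which every nonempty *trace* $\{v\in U:p\in v\}$, $p\in P$, induces a connected subgraph. The algorithm does not need these graphs.

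**Theorem 1.** A deterministic algorithm finds a cover of weight at most $(1+\varepsilon)\mathrm{OPT}$ for any $t$-supported instance and any $\varepsilon\in(0,1)$. Its running time is
$$n^{O_t\left(\varepsilon^{-6}\log^{13}(\varepsilon^{-1}\log n)\right)}$$
times a polynomial in the bit length of the input.

**Corollary 2.** The following weighted problems have a $(1+\varepsilon)$-approximation in time $n^{(\varepsilon^{-1}\log\log n)^{O(1)}}$:

- (a) set cover by pseudodisks, and more generally by non-piercing regions;
- (b) set cover by halfspaces in $\mathbb R^3$;
- (c) hitting set and dominating set for non-piercing regions;
- (d) covering vertices by metric balls of arbitrary radii in a graph excluding a fixed minor.

Parts (a) and (b) replace $\log n$ by $\log\log n$ in the exponent of both main results of [MRR]. For (c), I know of no earlier approximation scheme in this generality. Our running time is still superpolynomial, so the existence of a PTAS is not settled here.

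### Approach

The recursion of [MRR] has $O(\log n)$ levels. Each cut may lose a fraction of the *whole* optimum, so each cut needs precision about $\varepsilon/\log n$.

We use two kinds of cuts. Light items are separated with high precision, using a menu of only polylogarithmically many options (Section 3). This groups the points into *atoms*. We then partition the atoms (Section 4). The second cut is more expensive to describe, but it essentially harms only heavy items. An item is heavy for only $h=O(\log\log n)$ levels, so precision $1/\mathrm{poly}(h)$ suffices.

After $h$ further levels, all remaining items are light with respect to this cut. The subproblem then falls apart into atoms, and the cut can be forgotten. A dynamic program therefore needs to remember only $h$ expensive cuts.

Several ingredients are standard. Excluding flows by counting crossings follows Biswal–Lee–Rao [BLR] and Matoušek [M]; see also [KL]. We also use ball carving [A], region growing [LR, GVY], shifting [B], multiplicative updates [L], and random sampling in the style of [CS].

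## 2. Consequences of supports

Constants may depend on $t$. Fix an integer $b$ such that every $K_t$-minor-free graph on $k$ vertices has at most $bk$ edges (Mader's theorem). For $S\subseteq V$, write $\bigcup S$ for the set of points it covers.

We use two published results.

- **Quasi-uniform sampling [CGKS].** Suppose that, for every $U\subseteq V$ and $k\ge2$, there are $O(|U|k^{O(1)})$ distinct nonempty traces on $U$ of size at most $k$. Then weighted set cover has a deterministic polynomial-time $O(1)$-approximation.
- **The net theorem [HW].** Consider a set system of constant VC-dimension and a distribution $\mu$ on its ground set. With probability at least $1-\varphi$, a sample of $O(\eta^{-1}\log\frac1{\eta\varphi})$ independent draws hits every set of measure at least $\eta$.

**Lemma 3.** There are a constant $\alpha$ and a polynomial-time algorithm that, for any $\Pi\subseteq P$, returns a cover $\mathrm{Apx}(\Pi)$ of $\Pi$ whose weight is at most $\alpha$ times the minimum.

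*Proof.* We check the hypothesis of [CGKS] by a standard argument. Fix $U$ and $k\ge2$. Call two items *close* if they lie in a common trace on $U$ of size at most $k$.

Given $U'\subseteq U$, sample its items independently with probability $1/k$. With probability at least $1/(ek^2)$, a given close pair in $U'$ becomes a two-element trace on the sample, and hence an edge of its support. So $U'$ contains $O(k|U'|)$ close pairs.

We can therefore order $U$ so that every item has $O(k)$ later close partners. A trace of size at most $k$ consists of its first item and some of those partners. The traces have VC-dimension less than $t$, since a shattered $t$-set would have support $K_t$. By the Sauer–Shelah lemma there are $O(|U|k^{t-1})$ such traces. ∎

For $Q\subseteq P$ and $F\subseteq V$, let $\Gamma(Q,F)$ be the graph on $Q$ in which two points are adjacent if some item of $F$ contains both.

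An **atom system** is a family of disjoint nonempty subsets of $P$, called *atoms*, with the following property. Each atom $z$ has a set $F_z$ of items such that $\Gamma(z,F_z)$ is connected, and every item of $F_z$ meets $z$ and no other atom. Any family of singletons is an atom system, with $F_z=\emptyset$.

A *walk* is a sequence $z_0,v_1,z_1,\dots,v_k,z_k$ with $k\ge1$, in which the item $v_i$ meets the atoms $z_{i-1}$ and $z_i$. Two walks *conflict* if an item of one meets an atom of the other.

Let $H$ be $K_t$ with every edge replaced by a path of four edges. Put
$$m=|E(H)|,\qquad \kappa=\frac1{2m},\qquad \gamma=\frac{\kappa}{32}.$$

**Lemma 4.** In any atom system, assign an atom to each vertex of $H$, and assign to each edge a walk between the atoms of its ends. Then the walks of some two vertex-disjoint edges conflict.

*Proof.* Suppose not. Let $U$ consist of the items on the walks, together with $F_z$ for every atom $z$ on a walk. For an edge $e$, let $N(e)$ be the set of items of $U$ that meet an atom of its walk.

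For an atom $z$ on a walk, the traces of its points have a connected union in $G_U$, because $\Gamma(z,F_z)$ is connected. Consecutive atoms meet a common item. Hence $N(e)$ is connected. Also, $N(e)$ meets $N(f)$ whenever $e$ and $f$ share a vertex.

Conversely, if $v\in N(e)\cap N(f)$, then some edge $g$ shares a vertex with both $e$ and $f$. If $v$ lies on a walk, take $g$ to be the edge of that walk, and use the absence of conflicts. Otherwise $v\in F_z$ for an atom $z$ that lies on both walks. Then these walks conflict, so $e$ and $f$ share a vertex and we take $g=e$.

For a vertex $i$ of $K_t$, let $B_i$ be the union of $N(e)$ over the edges of $H$ at $i$. For an edge $ij$ of $K_t$, let $M_{ij}$ be the union of $N(e)$ over the two middle edges of its path. All these sets are connected. By the previous paragraph, the $B_i$ are pairwise disjoint and the $M_{ij}$ are pairwise disjoint. Moreover, $M_{ij}$ meets $B_i$ and $B_j$ but no other $B_k$. This gives a $K_t$ minor in $G_U$, a contradiction. ∎

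Suppose we have a distribution on a finite set of *labels*, each with an associated atom. A *routing* assigns to each ordered pair of labels a random outcome, which is either a walk between their atoms or failure. A *random route* is the outcome for two independently drawn labels.

**Corollary 5.** In any atom system:

- (a) The sets $\{v:v\text{ meets }z\}$, over all atoms $z$, have VC-dimension less than $m$.
- (b) If a random route fails with probability at most $\kappa$, then two independent random routes are conflicting walks with probability at least $4\kappa^2$.

*Proof.* (a) If $m$ items are shattered, identify them with the edges of $H$. For each vertex choose an atom that meets, among these items, exactly the incident ones. The resulting one-item walks contradict Lemma 4.

(b) Label the vertices of $H$ independently and route its edges independently. Let $\pi$ be the conflict probability. Lemma 4 gives $1\le m\kappa+\binom m2\pi$, so $\pi\ge1/m^2=4\kappa^2$. ∎

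## 3. A short menu of splits

**Lemma 6.** Let $Q\subseteq P$ with $|Q|\ge2$, let $F\subseteq V$, and let $q\ge1$ be an integer. In time polynomial in $n$ and $q$ we can compute $X,Z_0,\dots,Z_{q-1}\subseteq F$ such that, with $Q'=Q\setminus\bigcup X$:

1. $|X|=O(q^2\log^3n)$;
2. for every $j$, each component of $\Gamma(Q',F\setminus Z_j)$ has at most $(1-\kappa/4)|Q|$ points;
3. each item of $F$ meets $Q'\cap\bigcup Z_j$ for at most three values of $j$.

*Proof.* Put $L=4q\lceil\log_2 n\rceil+2q$ and $r=4(L+1)/\kappa$.

*Choosing $X$.* For $y\in\mathbb R_{\ge0}^F$ with $\sum_v y_v\le r$, give each point $p\in Q$ the length $1/r+\sum_{v\ni p}y_v$. Consider walks through singletons of $Q$ and items of $F$. Let $d(p,p')$ be the least total length of the points on such a walk from $p$ to $p'$, counted with repetition, or $\infty$ if there is none. By linear programming, choose $y$ to maximize $\mathbb E\min\{1,d(p,p')\}$ for independent uniform $p,p'\in Q$.

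This maximum is at least $\kappa$. Otherwise the minimax theorem gives a routing whose random route $\omega$ satisfies
$$\Pr[\omega\text{ fails}]+\frac1r\,\mathbb E[\#\text{points of }\omega]+r\max_{v\in F}\mathbb E[\#\text{points of }\omega\text{ in }v]<\kappa .$$
Then $\omega$ has fewer than $\kappa r$ items in expectation. Each of them contains a point of an independent route with probability less than $\kappa/r$. So two independent routes conflict with probability at most $2\kappa^2$, contradicting Corollary 5(b).

The vector $ry$ fractionally covers the points with $\sum_{v\ni p}y_v\ge1/r$. The greedy algorithm covers these points by a set $X\subseteq F$ of at most $r^2(1+\ln n)$ items. This proves (1). Every point of $Q'$ has length less than $2/r$.

*Choosing the $Z_j$.* Use the unweighted distance in the fixed graph $\Gamma'=\Gamma(Q',F)$. While some point $p$ is unprocessed, let $n_k$ count the unprocessed points within distance $2qk$ of $p$. Take the least $k\ge0$ with $n_{k+1}\le2n_k$; then $k\le\log_2n$. Make the $n_k$ inner points a *cluster*, and declare all $n_{k+1}$ points processed. In the end, the clusters contain at least half of $Q'$ and are at pairwise distance greater than $2q$.

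Let $f(p)$ be the distance from $p$ to the nearest cluster. Let $Z_j$ consist of the items of $F$ that contain points of $Q'$ with $f=j$ and with $f=j+1$. On any item of $F$, the function $f$ is constant or takes two consecutive values. In particular, $f\in\{j,j+1\}$ on $Q'\cap\bigcup Z_j$. This proves (3).

Let $z$ be a component of $\Gamma(Q',F\setminus Z_j)$. If $|z|=1$, or if $f>j$ throughout $z$, then $|z|\le|Q|/2$. Otherwise $f\le j<q$ throughout $z$, so all points of $z$ have the same nearest cluster. Their pairwise distances in $\Gamma'$ are then at most $L$. Hence $d\le2(L+1)/r=\kappa/2$ on $z\times z$, and
$$\kappa\le\mathbb E\min\{1,d\}\le\kappa/2+1-(|z|/|Q|)^2 .$$
This proves (2). ∎

## 4. Balanced colourings of atoms

Given a measure on the items, the *load* of an atom is the total mass of the items meeting it. In a red/blue colouring of the atoms, an item is *bichromatic* if it meets atoms of both colours. It is important that the next bound has no factor depending on $n$.

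**Lemma 7.** Let $\eta>0$ be smaller than a suitable constant. Suppose we are given an atom system and a positive probability distribution $x$ on $V$ with all loads at most $\eta$. In polynomial time we can colour the atoms so that the bichromatic items have mass $O(\eta^{1/3})$, and each colour is met by mass at most $1-\kappa/8$.

*Proof.* Call two items adjacent if they meet a common atom. Let $U$ initially be the set of items that meet some atom. We partition $U$ into a *discarded* set of mass $O(\eta^{1/3})$ and pairwise non-adjacent *clusters*, each of mass at most $1-\kappa/4$.

We work in phases with parameters $\theta=\eta,\eta^2,\eta^4,\dots$. At the start of a phase, the remaining set $U$ puts load at most $\theta$ on every atom. If $x(U)\le1/2$, we make $U$ the last cluster and stop. This happens at the latest when $\theta\le1/(2n)$. Otherwise the phase has two steps.

*Choosing lengths.* Let $y=x/x(U)$ on $U$, and take a rational $\beta\in[2\sqrt\theta,4\sqrt\theta]$. Consider lengths $a_v\ge0$ with $\sum_{v\in U}y_va_v\le\beta$. Let $d(u,v)$ be the least total length of a path of items of $U$ from $u$ to $v$, both ends included. By linear programming, choose the lengths to maximize $\mathbb E\min\{1,d(u,v)\}$ for independent $u,v\sim y$.

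This maximum is at least $\kappa$. Otherwise minimax gives a random choice of paths that fails with probability less than $\kappa$ and uses each $v$ with probability less than $\kappa y_v/\beta$. Use items as labels, associating with each a fixed atom that it meets. A path of $k$ items becomes a walk with $k+1\le2k$ atoms. A random route thus has at most $2\kappa/\beta$ atoms in expectation. Each fixed atom is met by an item of an independent route with probability at most $2\theta\kappa/\beta$. So the conflict probability is at most $8\kappa^2\theta/\beta^2\le2\kappa^2$, contradicting Corollary 5(b).

*Growing regions.* While some atom $z$ has load at least $\theta^2$ from the current $U$, do the following. For $v\in U$, let $\lambda_v$ be the least total length of the items preceding $v$ on a path in $U$ that starts at an item meeting $z$. Put $J_v=[\lambda_v,\lambda_v+a_v)$, taken to be empty if $\lambda_v=\infty$, and
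$$g(\rho)=\beta\theta^2+\sum_{v\in U}x_v\,\bigl|J_v\cap[0,\rho]\bigr| .$$
The function $g$ is continuous and piecewise linear, with values in $[\beta\theta^2,\beta\theta^2+\beta]$. Its right derivative is $x(\{v:\rho\in J_v\})$. Since $\ln g$ increases by at most $\ln(1+\theta^{-2})$, we can find $\rho\in[0,\kappa/4]$ with
$$x(\{v:\rho\in J_v\})=O(\log(1/\theta))\,g(\rho).$$
Discard the items with $\rho\in J_v$. Make the items with $\lambda_v+a_v\le\rho$ a cluster. Remove both sets from $U$.

The cluster has no neighbour left in $U$. Its pairwise $d$-distances are at most $\kappa/2$. By the last calculation in Lemma 6, its $y$-mass, and hence its $x$-mass, is at most $1-\kappa/4$.

Each iteration removes all items meeting $z$, so a phase has at most $\theta^{-2}$ iterations. Only removed items contribute to the sum in $g(\rho)$. The values $g(\rho)$ in one phase therefore total at most $2\beta$, and the phase discards mass $O(\sqrt\theta\log(1/\theta))$. Over all phases this is $O(\eta^{1/3})$.

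*Colouring.* Form a first group by taking clusters in order of decreasing mass, until their mass reaches $\kappa/4$ or none remain. The other clusters form a second group. Each group has mass at most $1-\kappa/4$. Colour an atom red if an item of the first group meets it, and blue otherwise. Only discarded items can be bichromatic. Each colour is met by mass at most $1-\kappa/4+O(\eta^{1/3})\le1-\kappa/8$. ∎

We need this conclusion for a distribution that the algorithm does not know.

**Lemma 8.** Given an atom system and a sufficiently small $\eta>0$, we can compute in time $n^{O(1/\eta^2)}$ a list of colourings with the following property. For every distribution $\mu$ on $V$ with all loads at most $\eta$, some listed colouring has bichromatic $\mu$-mass $O(\eta^{1/3})$, and each of its colours is met by $\mu$-mass at most $1-2\gamma$.

*Proof.* Explore a tree of distributions $x$, starting from the uniform one. At each node, define at most three *test sets*.

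- If some atom has $x$-load greater than $2\eta$, fix one such atom. The only test set consists of the items missing it.
- Otherwise, apply Lemma 7 with $2\eta$ and add its colouring to the list. The test sets are the bichromatic items, the items meeting red, and the items meeting blue.

For each test set $E$, form a child by multiplying $x$ on $E$ by $1+\eta$ and normalizing. Explore to depth $\lceil2\eta^{-2}\ln n\rceil+1$.

If $\mu(E)>x(E)+\eta$, this update changes the relative entropy $\mathrm{KL}(\mu\|x)$ by
$$\ln(1+\eta x(E))-\mu(E)\ln(1+\eta)\le\eta x(E)-\eta\mu(E)+\eta^2/2<-\eta^2/2 .$$
The relative entropy is nonnegative and initially at most $\ln n$. So some explored node has $\mu(E)\le x(E)+\eta$ for all its test sets. This node is not of the first kind, because there $\mu(E)\ge1-\eta>x(E)+\eta$. Its colouring has the required properties, since $1-\kappa/8+\eta\le1-2\gamma$. ∎

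## 5. Cells and frames

### Parameters

We may assume $n\ge16$ and $\varepsilon\ge1/n$, since otherwise brute force suffices. Solving components separately, we may also assume that $\Gamma(P,V)$ is connected. We prove the ratio $1+O(\varepsilon)$; rescaling $\varepsilon$ then gives Theorem 1.

Let $W_0=w(\mathrm{Apx}(P))$ and $W_i=(1-\gamma)^iW_0$. Choose positive integers $I,D=O(\log n)$ with
$$W_I\le\frac{\varepsilon W_0}{\alpha^2n},\qquad(1-\kappa/4)^Dn\le1 .$$
Put
$$q=\lceil12DI/\varepsilon\rceil,\qquad h=\lceil c_1\log(\varepsilon^{-1}\log n)\rceil,\qquad\delta=\frac{\varepsilon}{4h^2},$$
$$\eta=c_2\delta^3,\qquad s=\lceil c_3h/\eta\rceil,\qquad N=b(b+hs).$$
Choose $c_2$ small enough that Lemma 8 applies and gives bichromatic mass at most $\gamma\delta$. The constant $c_3$ is fixed in Lemma 10, independently of $c_1\ge1$. Finally, let $\xi=O(q^2\log^3n)$ be the bound on $|X|$ in Lemma 6, and choose $c_1$ so large that
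$$N D\,\xi\,(1-\gamma)^{h-1}\le\varepsilon/I.\tag{1}$$
This is possible because $ND\xi I/\varepsilon$ is bounded by a polynomial in $h$, $1/\varepsilon$ and $\log n$.

### Cells

A **cell** is a tuple $C=(Q,Q^\circ,F,\tau)$, with $Q^\circ\subseteq Q\subseteq P$ and $F\subseteq V$, that can be obtained from the root $(P,P,V,\infty)$ by the two operations below. The points of $Q^\circ$ are called *clean*.

- **Lower** to a threshold $\tau'\in\{W_0,\dots,W_{I+h}\}$ with $\tau'\le\tau$. Replace $\tau$ by $\tau'$, and remove from $F$ the items heavier than $\tau'$.
- **Split** with index $j\in\{0,\dots,q-1\}$, provided $|Q|\ge2$. Apply Lemma 6 to $(Q,F)$. Each component $z$ of $\Gamma(Q',F\setminus Z_j)$ gives a child
$$\Bigl(z,\ (z\cap Q^\circ)\setminus\textstyle\bigcup Z_j,\ \{v\in F\setminus Z_j:v\text{ meets }z\},\ \tau\Bigr).$$
 The split *buys* the items of $X$. It *disturbs* the items of $F$ that meet $Q'\cap\bigcup Z_j$.

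Both operations preserve the following property.

> **(C)** Every item of $F$ weighs at most $\tau$. Every item of $V$ that weighs at most $\tau$ and contains a clean point belongs to $F$.

Call a family of cells *separated* if their point sets are disjoint, their item sets are disjoint, and no item of one cell contains a point of another. Lowering a member, or replacing a member by its children, preserves this property.

The history of a cell contains at most $D$ splits, and consecutive lowerings can be merged. A cell is determined by this sequence of operations and one of its points. So the number of cells is at most
$$n\bigl((I+h+2)(q+1)\bigr)^{D+1}=n^{O(h)}.$$

Call $z$ a **simple atom** of $C$ if it is a component of $\Gamma(Q_C\setminus\bigcup T,F_C)$ for some $T\subseteq V$ with $|T|\le b$. There are $n^{O(h)}$ such pairs $(C,z)$.

For $T\subseteq V$, call $C$ **$T$-bad** if some component of $\Gamma(Q_C\setminus\bigcup T,F_C)$ is not a component of $\Gamma(Q_C\setminus\bigcup T',F_C)$ for any $T'\subseteq T$ with $|T'|\le b$. A one-point cell is never $T$-bad.

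**Lemma 9.** A separated family contains at most $b|T|$ cells that are $T$-bad.

*Proof.* Let $C_1,\dots,C_k$ be the bad cells, with witnessing components $z_1,\dots,z_k$. Let $V_i$ be the set of items of $F_{C_i}$ that meet $z_i$. It is nonempty, since otherwise $z_i$ is an isolated point and $T'=\emptyset$ would do. The sets $V_1,\dots,V_k,T$ are pairwise disjoint. Let $U$ be their union.

By separation, the trace on $U$ of a point of $Q_{C_i}$ lies in $V_i\cup T$. For a point of $z_i$ it lies in $V_i$. Since $\Gamma(z_i,V_i)$ is connected, $V_i$ is connected in $G_U$. Let $T_i$ be the set of its neighbours in $T$.

Suppose an item of $V_i$ contains a point $p\in Q_{C_i}\setminus z_i$. Then $p\in\bigcup T$, so the trace of $p$ meets both $V_i$ and $T$. Being connected, the trace contains an edge between them. Hence $p\in\bigcup T_i$. It follows that $z_i$ is a component of $\Gamma(Q_{C_i}\setminus\bigcup T_i,F_{C_i})$, and therefore $|T_i|\ge b+1$.

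Contracting each $V_i$ in $G_U$ gives $(b+1)k\le b(k+|T|)$. ∎

### Frames

A **frame** consists of a separated family of cells and a set $R\subseteq P$. Its *atoms* are the components of the graphs $\Gamma(Q_C\cap R,F_C)$, over its cells $C$. An item of $F_C$ meets at most one atom of the frame, so the atoms form an atom system.

If $z$ is a simple atom of $C$, its *trivial frame* has the single cell $C$ and $R=z$. A **round of level $i$** changes a frame as follows.

1. Lower every cell to $W_{i+h}$.
2. *Select* a set $S$ of at most $s$ items, and remove $\bigcup S$ from $R$.
3. Perform at most $N$ *chains*. A chain is given by a point $p$ and at most $D$ indices. It repeatedly splits the current cell containing $p$, using these indices in order.

Every new atom lies inside an old atom. Every point of an old atom lies in a new atom, a selected item or a bought item.

A frame is **admissible** if it arises from a trivial frame by at most $h$ rounds. There are at most $n(q+1)^D=n^{O(h)}$ chains. So the admissible frames can be enumerated in time $n^{O(h^2N)}=n^{O(h^3s)}$.

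**Lemma 10.** Let $\Phi$ arise from a trivial frame by fewer than $h$ rounds, and let its thresholds be at least $W_{i+h}$, where $i<I$. Let $O\subseteq V$. Then there is $O^*\subseteq O$ with $w(O^*)\le(3D/q)\,w(O)$ such that the following holds. For every distribution $\mu$ supported on $O$, some round of level $i$, selecting a set $S\subseteq O$, has these properties:

- (a) every new atom is simple and has $\mu$-load at most $\eta$;
- (b) every item of $O$ disturbed during the round lies in $O^*$;
- (c) the bought items weigh at most $(\varepsilon/I)W_{i+1}$ in total.

*Proof.* Lower the cells of $\Phi$ to $W_{i+h}$. Build a forest below them by splitting until only one-point cells remain. At each cell $C$, use an index that disturbs at most a $3/q$ fraction of the weight of $O\cap F_C$. Such an index exists by Lemma 6(3).

The forest has depth at most $D$, and the cells at each depth are separated. So the set $O^*$ of items of $O$ disturbed anywhere in the forest has weight at most $(3D/q)w(O)$. We use only splits from this forest, which gives (b).

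Let $T_{\rm old}$ consist of at most $b$ items defining the initial simple atom $z_0$, together with the items selected in the earlier rounds. Draw $s$ independent samples from $\mu$, and let $S$ be the set of sampled items. Put $T=T_{\rm old}\cup S$, so $|T|\le b+hs$.

Fix a depth, and fix at most $b$ elements among the items of $T_{\rm old}$ and the $s$ sample positions. Condition on the samples in the chosen positions, and let $T'$ be the resulting set of items. The components of $\Gamma(Q_C\setminus\bigcup T',F_C)$, over all cells $C$ at that depth, form an atom system. Apply Corollary 5(a) and the net theorem to the other samples, of which there are at least $s-b$. They meet every atom of load at least $\eta$, except with probability at most
$$\varphi=\frac1{2(D+1)(b+hs+1)^b}.$$
Indeed, $\log(1/(\eta\varphi))=O(h+\log c_3)$, so a large constant $c_3$ suffices. By a union bound, we can fix $S$ so that this holds for all depths and all choices.

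Now go down the forest from its roots, splitting each current cell that is $T$-bad. The split cells with no split child form a separated family of bad cells. By Lemma 9 there are at most $b|T|\le N$ of them. One chain for each performs all the splits. There are at most $ND$ splits, each buying at most $\xi$ items of weight at most $W_{i+h}$. Thus (1) gives (c).

Finally, let $C$ be a cell of the new frame. Point sets and item sets only shrink along a history, and $T$ contains the items defining $z_0$. So each component of $\Gamma(Q_C\setminus\bigcup T,F_C)$ lies inside $z_0$ or is disjoint from it. The new atoms in $C$ are exactly the components inside $z_0$.

Since $C$ is not $T$-bad, each new atom is a component of $\Gamma(Q_C\setminus\bigcup T',F_C)$ for some $T'\subseteq T$ with $|T'|\le b$. In particular, it is simple. No item of $S$ meets it, so its load is less than $\eta$. This proves (a). ∎

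## 6. The algorithm

Each admissible frame supplies two types of *divisions*, which are lists of disjoint subsets of $P$.

- **Type 1:** the clean parts $z\cap Q_C^\circ$ of all its atoms $z$, where $C$ is the cell of $z$.
- **Type 2:** the union of the red atoms and the union of the blue atoms, for any colouring in the list of Lemma 8.

A *basic set* is a member of a division. The root cell shows that $P$ is basic. A **piece** is the empty set or an intersection of at most $h+1$ basic sets.

The algorithm stores a cover $\mathrm{sol}(\Pi)$ for each piece $\Pi$, initially $\mathrm{Apx}(\Pi)$. It then makes $2I$ sweeps. In a sweep it considers every piece $\Pi$, every set $S$ of at most $s$ items, and every division $(B_1,\dots,B_k)$ for which all $\Pi\cap B_j$ are pieces. It replaces $\mathrm{sol}(\Pi)$ by
$$S\ \cup\ \mathrm{Apx}\Bigl(\Pi\setminus\bigl(\textstyle\bigcup S\cup B_1\cup\dots\cup B_k\bigr)\Bigr)\ \cup\ \bigcup_j\mathrm{sol}(\Pi\cap B_j)\tag{2}$$
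if this is lighter. The output is $\mathrm{sol}(P)$, which is always a cover.

There are $n^{O(h^3s+\eta^{-2})}$ divisions. Since $\eta=\Theta(\varepsilon^3/h^6)$ and $s=O(h^7/\varepsilon^3)$, the number of pieces and the running time are
$$n^{O(h(h^3s+\eta^{-2}))}=n^{O(h^{13}/\varepsilon^6)}.$$

## 7. The approximation ratio

We build a tree of applications of (2), of depth at most $2I$, whose total cost is $(1+O(\varepsilon))\mathrm{OPT}$. By induction on the sweeps, the output costs no more than this tree.

### The invariant

A *node of level $i$* has the following data.

1. A nonempty piece $\Pi$ and a cover $O$ of $\Pi$ with $w(O)\le W_i$.
2. A simple atom $z_0$ of a cell $C$, and *pending levels* $j_1<\dots<j_k$ in $[i-h,i-1]$.
3. Frames $\Phi_0,\dots,\Phi_k$, all of whose atoms are simple. Here $\Phi_0$ is the trivial frame of $z_0$, and $\Phi_l$ arises from $\Phi_{l-1}$ by a round of level $j_l$.
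4. Basic sets $B_1,\dots,B_k$ such that $B_l\cap z_0$ is a union of atoms of $\Phi_l$, and
$$\Pi=(z_0\cap Q_C^\circ)\cap B_1\cap\dots\cap B_k .$$
5. For each item of $O$, a set of *tags* from $\{j_1,\dots,j_k\}$, satisfying (T) below.

Every point of $\Pi$ lies in an atom of each $\Phi_l$. Call it *clean in $\Phi_l$* if it is clean in its cell there. All points of $\Pi$ are clean in $\Phi_0$.

> **(T)** If $p\in\Pi$ is clean in $\Phi_{l-1}$ but not in $\Phi_l$, then every item of $O$ that contains $p$ and weighs at most $W_{j_l+h}$ has tag $j_l$.

The root has level $0$, the root cell, $\Pi=z_0=P$, an optimal cover $O$, and no pending levels. At a level $i<I$, we first perform a forgetting step if $i-h$ is pending. We then perform a cutting step on each resulting node. The thresholds used along a branch decrease, so all lowerings are legal.

### The forgetting step

Suppose $j_1=i-h$. Every item of $O$ weighs at most $W_i=W_{j_1+h}$, which is the threshold of $\Phi_1$. Apply (2) with $S=\emptyset$ and the type 1 division of $\Phi_1$.

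The points passed to $\mathrm{Apx}$ are those not clean in $\Phi_1$. By (T), the items with tag $j_1$ cover them. So this call costs at most $\alpha$ times the weight of those items. Erase tag $j_1$.

For each atom $z$ of $\Phi_1$, with cell $C'$, create a child of level $i$ if $\Pi'=\Pi\cap z\cap Q_{C'}^\circ$ is nonempty. In that case $z\subseteq z_0\cap B_1$ and $Q_{C'}^\circ\subseteq Q_C^\circ$, so
$$\Pi'=(z\cap Q_{C'}^\circ)\cap B_2\cap\dots\cap B_k .$$
Thus $B_1$ has disappeared from the description.

The child's cover consists of the items of $O$ that meet $\Pi'$. By (C), such an item lies in $F_{C'}$, so it meets no other atom of $\Phi_1$. Hence no item goes to two children.

The child's simple atom is $z$, and its pending levels are $j_2,\dots,j_k$. To obtain its frames, start from the trivial frame of $z$ and repeat the later rounds, omitting the chains outside $C'$. The resulting atoms are exactly the atoms of $\Phi_2,\dots,\Phi_k$ inside $z$, with the same cells. So the invariant holds.

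### The cutting step

Now $k<h$. If $w(O)\le W_{i+1}$, pass to level $i+1$ without any change.

Otherwise apply Lemma 10 to $\Phi_k$ and $O$, and give tag $i$ to every item of $O^*$. Let $A$ be the set of *active* items: those items of $O$ that have a tag or weigh more than $W_{i+h}$. Define a distribution on $O$ by
$$\mu(v)=(1-\gamma)\frac{w_v}{w(O)}+\gamma\,\frac{w_v\mathbf 1[v\in A]}{w(A)},$$
or by $\mu(v)=w_v/w(O)$ if $A=\emptyset$. Lemma 10 gives a round that selects some $S\subseteq O$ and produces an admissible frame $\Phi_{k+1}$.

Its atoms have $\mu$-load at most $\eta$. Take the colouring that Lemma 8 guarantees for $\mu$, and let $B,B'$ be the unions of its two colour classes. Apply (2) with $S$ and the division $(B,B')$.

The points passed to $\mathrm{Apx}$ lie in bought items. By Lemma 10(c), this call costs at most
$$\alpha(\varepsilon/I)W_{i+1}\le\alpha(\varepsilon/I)\,w(O).\tag{3}$$

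The nonempty sets among $\Pi\cap B$ and $\Pi\cap B'$ are the pieces of children of level $i+1$. Each child appends the pending level $i$, the frame $\Phi_{k+1}$, and its own set $B$ or $B'$. Its cover $O'$ consists of the items of $O$ that meet its piece, with their tags. Items of $S$ go to neither child. Since
$$(1-\gamma)\frac{w(O')}{w(O)}\le\mu(O')\le1-2\gamma\le(1-\gamma)^2,$$
we have $w(O')\le W_{i+1}$.

To check (T), let $p$ be a point of a child that stops being clean during the new round. This happens in a split with $p\in Q^\circ\cap Q'\cap\bigcup Z_j$. By (C), any item of $O$ that contains $p$ and weighs at most $W_{i+h}$ belongs to the item set of the cell being split. It is therefore disturbed. By Lemma 10(b) it has tag $i$.

Finally, only active items can go to both children. Suppose $v\in O\setminus A$ contains a point $p$ of a child. The item $v$ has no tag, and its weight is at most $W_{j+h}$ for every pending level $j\le i$. By (T), $p$ is clean in $\Phi_{k+1}$. By (C), $v$ belongs to the item set of the cell of $p$, so it meets only one atom.

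The bichromatic $\mu$-mass is at most $\gamma\delta$. By the definition of $\mu$,
$$w(\text{items sent to both children})\le\delta\,w(A).\tag{4}$$

### The total cost

At level $I$ we stop and use $\mathrm{Apx}$. The pieces at this level are disjoint and nonempty, so these calls cost at most $n\alpha W_I\le\varepsilon\,\mathrm{OPT}$.

For the remaining costs, follow *copies* of items through the tree. The root has one copy of each item of its optimal cover. When an item goes to two children, one child receives the existing copy. The other receives a new copy with the same tags, of which there are at most $h$. Define:

- $\Delta$, the total weight of the new copies;
- $\Lambda=\mathrm{OPT}+\Delta$, the total weight of all copies;
- $\Theta$, the total weight of all tags ever placed on copies, including inherited tags, where a tag weighs as much as its item.

A copy takes part in at most one cutting step per level. So Lemma 10 gives
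$$\Theta\le I\,\frac{3D}{q}\,\Lambda+h\Delta\le\frac\varepsilon4\Lambda+h\Delta .$$

A copy of $v$ is active because of its weight only at levels $i$ with $W_{i+h}<w_v\le W_i$. There are at most $h$ such levels. A tag $j$ is present only in the cutting steps of levels $j,\dots,j+h-1$. Summing (4) over the tree gives
$$\Delta\le\delta h(\Lambda+\Theta)=\frac{\varepsilon}{4h}(\Lambda+\Theta).$$
These two inequalities imply $\Theta\le\varepsilon\Lambda$ and $\Delta\le\varepsilon\Lambda/2$. Hence $\Lambda\le(1+\varepsilon)\mathrm{OPT}$.

Each copy is selected at most once, so the sets $S$ cost at most $\Lambda$ in total. Each tag is erased at most once, so the forgetting steps cost at most $\alpha\Theta\le\alpha\varepsilon\Lambda$. By (3), the calls to $\mathrm{Apx}$ in cutting steps cost at most $\alpha\varepsilon\Lambda$ over all $I$ levels. The total cost is at most
$$(1+2\alpha\varepsilon)\Lambda+\varepsilon\,\mathrm{OPT}=(1+O(\varepsilon))\,\mathrm{OPT}.$$
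This proves Theorem 1. ∎

## 8. Proof of Corollary 2

**Parts (a) and (c).** Raman and Ray [RR] prove the following, under the usual general-position assumptions. Let $\mathcal B$ and $\mathcal R$ each be a family of connected non-piercing regions in the plane; either may be a set of points. Then there is a planar graph on $\mathcal B$ in which the members meeting any given member of $\mathcal R$ induce a connected subgraph.

Subfamilies remain non-piercing, so the set cover, hitting set and dominating set instances are $5$-supported. Pseudodisks are non-piercing.

**Part (d).** Browne and Chang [BC] prove that any family of balls in a $K_t$-minor-free graph is the vertex set of a $K_t$-minor-free graph in which the balls containing any given vertex induce a connected subgraph. These instances are therefore $t$-supported.

**Part (b).** We begin as in [MRR]. If the closed halfspaces of an optimal solution cover $\mathbb R^3$, then at most four of them do, by Helly's theorem. Enumeration handles this case.

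Otherwise they all miss some open cell of the arrangement of the bounding planes. Try a point $o$ from each of the $O(n^3)$ cells, discard the halfspaces containing $o$, and solve the remaining instance if it is feasible. It remains to show that any finite family $U$ of halfspaces missing the origin has a planar support.

Write each halfspace as $\{p:\langle a,p\rangle\ge1\}$ and identify it with the vector $a$. Scale these vectors up slightly, and then perturb them into general position together with the origin. This can be done without changing any trace of a point of $P$. Add four dummy vectors that surround the origin and are short enough to lie in no trace.

Start with the graph of the convex hull of all these vectors, which is a planar triangulation. The hull vertices in the trace of $p$ induce a connected subgraph, because each has a monotone edge path to the face maximizing $\langle\cdot,p\rangle$. Every other vector lies in the tetrahedron $\mathrm{conv}(0,a_1,a_2,a_3)$ of some face $a_1a_2a_3$.

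While such a tetrahedron contains uninserted vectors, choose among them a vector $u=\sum_i\lambda_ia_i$ with $\sum_i\lambda_i$ largest. Join $u$ to $a_1,a_2,a_3$, replacing the face by three faces. The graph remains planar. By the choice of $u$, no other uninserted vector of this tetrahedron lies in $\mathrm{conv}(u,a_1,a_2,a_3)$. So they all lie in the tetrahedra of the three new faces, and the process can continue.

Since $\lambda_i\ge0$ and $\sum_i\lambda_i\le1$, every trace containing $u$ contains some $a_i$. Each insertion therefore keeps all traces connected. At the end, delete the dummy vectors. The result is a planar support, and Theorem 1 applies. ∎
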